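\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{col}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\re}{\mathrm{Re}\,}
\def\qed{{\hfill{\vrule height5pt width3pt depth0pt}\medskip}}

\begin{document}
\begin{center}
{\bf \LARGE Energy cascade from finitely many modes and universality in the resonant cubic Schr\"odinger system}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct a trigonometric polynomial whose evolution under the resonant system of the cubic Schr\"odinger equation on $\T^2$ sends all but an arbitrarily small fraction of its kinetic energy to infinite frequency. Its $H^s$ norm is comparable to $t^{s-1}$ for every $s\geq 1$. We also show that the flow of every polynomial vector field on a sphere is an exact subsystem, with finitely many modes, of the same resonant system. Both results come from a mechanism which cancels the self-interaction of the modes. We give applications to the full equation on $\T^2$ and on $\R\times\T^2$.
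\end{abstract}

\section{Introduction}

This paper is about the transfer of energy between Fourier modes in the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}
 i\partial_t u+\Delta u=|u|^2u, \label{eq:nls}
\end{equation}
and in the resonant system which governs its small solutions on $\T^2$ and on $\R\times\T^2$. In \cite{CK} (see also \cite{GK}) a large but finite growth of Sobolev norms was obtained by shadowing a chain of heteroclinic connections of the resonant system. The geometry of this shadowing was explained in \cite{DSZ}. The connections are not transversal, and each transition uses up a new direction in which the initial condition has to be adjusted. Hence the longer the chain, the more modes must be excited at time zero.

The unbounded orbits found later share this feature. They were constructed for the resonant system in \cite{H}, for NLS on $\R\times\T^2$ in \cite{HPTV}, and recently for NLS on $\T^2$ in \cite{Ch}. In each of them infinitely many finite transfers are planted in the initial or asymptotic datum, at higher and higher frequencies. This leaves a basic question: can the dynamics create an infinite cascade by itself, from a datum with \emph{no} high frequencies? Spreading from a trigonometric polynomial to arbitrarily high modes was proved in \cite{CF}, but it does not give growth of Sobolev norms. Growth from polynomial data is known for an integrable relative of the Szeg\H{o} equation \cite{X}.

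A second question is which motions, other than heteroclinic chains, the resonant system contains. Periodic and quasi-periodic exchanges of energy are described in \cite{HPTV}. Chaotic exchanges were found in \cite{GGMP} for resonant models of the wave, beam and Hartree equations.

We answer both questions for the resonant system. Theorem~\ref{thm:cascade} gives a finitely supported datum whose energy escapes to infinity, with $h^s$ norm comparable to $t^{s-1}$ at all large times. Theorem~\ref{thm:univ} shows that every polynomial flow on a sphere occurs exactly on a finite set of modes. No shadowing is involved. We replace each mode by a fixed cluster of modes, designed so that the interactions inside the cluster cancel the self-interaction. The system that remains has large invariant real subspaces, on which the dynamics can be prescribed.

For the full equation we obtain statements for all large times on $\R\times\T^2$, and for long finite times on $\T^2$. We do not prove that a trigonometric polynomial has an unbounded orbit under the full equation on $\T^2$.

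Several ingredients have predecessors. Product sets of frequencies in generic position are used in \cite{CK}. Merging two perpendicular high frequencies with the help of a low one is the basic step of \cite{Ch}. Our cascade reduces to a variant of the dyadic model of \cite{KP}, and we study it with a Lyapunov function of the kind used in \cite{Che}. The reduction of polynomial flows to quadratic systems of rotations follows the work on the universality of the Euler equations \cite{T,TdL}, where the manifold depends on the flow to be embedded. Here the equation and the domain are fixed.

The results are stated in Section~\ref{sec:results}, and Section~\ref{sec:idea} explains the idea behind them. Section~\ref{sec:conf} introduces configurations of frequencies, and Section~\ref{sec:main} contains the cancellation theorem. We apply it to finite configurations in Section~\ref{sec:univ} and to an infinite one in Section~\ref{sec:diffusion}. In Section~\ref{sec:nls} we return to NLS.

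\subsection{Notation}

We identify $\Z^2$ with $\Z[i]\subset\C$. We write $\Z_k=\Z/k\Z$, and $\F_2$ is the field with two elements. For a sequence $a=(a_p)_{p\in\Z^2}$ we set
\[
 \|a\|_{h^s}^2=\sum_p(1+|p|^2)^s|a_p|^2,\qquad M(a)=\sum_p|a_p|^2,\qquad H(a)=\sum_p|p|^2|a_p|^2 .
\]
We call $M$ the mass and $H$ the kinetic energy. The letters $c,C$ in estimates denote positive constants, and $f\asymp g$ means $cg\leq f\leq Cg$.

\section{The resonant system, the statement of the results}
\label{sec:results}

\subsection{The resonant system}

The resonant system of (\ref{eq:nls}) is
\begin{equation}
 i\dot a_p=\sum_{\substack{p_1-p_2+p_3=p\\ |p_1|^2-|p_2|^2+|p_3|^2=|p|^2}} a_{p_1}\bar a_{p_2}a_{p_3},\qquad p\in\Z^2. \label{eq:rs}
\end{equation}
The right hand side is a continuous cubic map on $\ell^1$, so solutions in $\ell^1$ are unique. Smooth solutions preserve $M$ and $H$.

The conditions in the sum say that $p,p_1,p_2,p_3$ form a rectangle, possibly degenerate. Separating the degenerate ones we get
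\begin{equation}
 i\dot a_p=2Ma_p-|a_p|^2a_p+2Q(a)_p,\qquad Q(a)_p=\sum a_{p_1}\bar a_{p_2}a_{p_3}. \label{eq:rs2}
\end{equation}
The sum defining $Q$ has one term for each nondegenerate rectangle with vertex $p$, and $p_2$ is the vertex opposite to $p$. We refer to $-|a_p|^2a_p$ as the \emph{self-interaction}.

\subsection{The main results}

\begin{theorem}
\label{thm:cascade}
For every $\varepsilon>0$ there exist $c>0$ and a solution $a(t)$, $t\geq0$, of (\ref{eq:rs}), bounded in $\ell^1$, such that $a(0)\neq0$ is finitely supported and, for all $t\geq0$,
\begin{eqnarray}
 \sum_{|p|\geq c(1+t)}|p|^2|a_p(t)|^2&\geq&(1-\varepsilon)H(a(0)), \label{eq:escape}\\
 \|a(t)\|_{h^s}&\asymp&(1+t)^{s-1}\qquad\mbox{for every } s\geq1. \label{eq:rate}
\end{eqnarray}
The constants in (\ref{eq:rate}) depend on $s$ and $\varepsilon$. The number of nonzero modes of $a(0)$ does not depend on $\varepsilon$.
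\end{theorem}

The exponent $s-1$ is the one in the upper bound $t^{s-1+\delta}$, $\delta>0$, known for NLS on $\T^2$ and integer $s\geq2$ \cite{PTV}.

\begin{theorem}
\label{thm:univ}
Let $X$ be a polynomial vector field on $\R^{n+1}$ tangent to the unit sphere $S^n$. There exist a finite set $\Sigma\subset\Z^2$, modes $p_0,\dots,p_n\in\Sigma$ and a polynomial embedding $\Psi:S^n\to\C^\Sigma$ with the following property. For every orbit $z(t)\in S^n$ of $X$,
\[
 a(t)=e^{-2iMt}\,\Psi(z(t)),\qquad M=M(\Psi(z(0))),
\]
is a solution of (\ref{eq:rs}), and $|a_{p_j}(t)|=1+z_j(t)$ for $j=0,\dots,n$. The set $\Sigma$ depends only on $n$ and on the degree of $X$.
\end{theorem}

\begin{col}
\label{col:dense}
Let $\mathcal M$ be a closed manifold and $r\geq1$ an integer. The vector fields on $\mathcal M$ whose flow embeds, up to a common phase, into (\ref{eq:rs}) restricted to a finite set of modes are $C^r$-dense.
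\end{col}

Thus every structurally stable flow occurs in (\ref{eq:rs}), up to orbit equivalence, and some finite subsystems have positive topological entropy. Since there is a Turing complete polynomial vector field on a sphere \cite{CMP}, one finite subsystem is Turing complete.

\subsection{Consequences for NLS}

\begin{theorem}
\label{thm:torus}
Let $a(t)$ be a solution given by Theorem~\ref{thm:cascade} or Theorem~\ref{thm:univ}. Let $f=\sum_pa_p(0)e^{ip\cdot x}$, and let $u_\lambda$ solve (\ref{eq:nls}) on $\T^2$ with $u_\lambda(0)=\lambda f$. There is $c_0>0$ such that, for small $\lambda>0$,
\begin{equation}
 \sum_p\big|\widehat u_\lambda(t,p)-\lambda e^{-i|p|^2t}a_p(\lambda^2t)\big|\leq\lambda^2,\qquad 0\leq t\leq t_\lambda:=c_0\lambda^{-2}\log(1/\lambda). \label{eq:approx}
\end{equation}
In the case of Theorem~\ref{thm:cascade}, at time $t_\lambda$ the modes with $|p|\geq c\log(1/\lambda)$ carry at least a fraction $1-3\varepsilon$ of the initial kinetic energy. If $\varepsilon<1/3$, then for every $s>1$
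\[
 \|u_\lambda(t_\lambda)\|_{H^s}\geq c_s\big(\log(1/\lambda)\big)^{s-1}\|u_\lambda(0)\|_{H^s}.
\]
\end{theorem}

\begin{rem}
The function $qu_\lambda(q^2t,qx)$, with $q$ a large integer and $\lambda=\delta q^{-1-s}$, also solves (\ref{eq:nls}). Its $H^s$ norm goes from $O(\delta)$ to at least $c\,\delta(\log q)^{s-1}$. So the theorem of \cite{CK} holds with one fixed profile $f$, however small the initial norm and however large the final one.
\end{rem}

\begin{theorem}
\label{thm:guide}
Fix an integer $N\geq30$ and consider (\ref{eq:nls}) on $\R\times\T^2$.
\begin{enumerate}
\item There is a solution $U\in C((0,\infty);H^N)$ such that $\|U(t)\|_{H^s}\asymp(\log t)^{s-1}$ for all large $t$ and all $1\leq s\leq N$.
\item Let $z(t)$ and $p_j$ be as in Theorem~\ref{thm:univ}. For every small $\eta>0$ there is a solution $U\in C((0,\infty);H^N)$ such that, for $j=0,\dots,n$ and $t\to\infty$,
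\[
 \int_{-1}^1|\widehat U(t,\xi,p_j)|^2d\xi=2\eta^2\big(1+z_j(\pi\eta^2\log t)\big)^2+o(1).
\]
\end{enumerate}
\end{theorem}

For comparison, the lower bound in \cite{HPTV} is $\exp(c(\log\log t)^{1/2})$, along a sequence of times.

\section{The geometric idea of cancelling the self-interaction}
\label{sec:idea}

Suppose for a moment that the first two terms on the right of (\ref{eq:rs2}) were absent, so that the equation is $i\dot x=2Q(x)$. Take one rectangle. Put real amplitudes $y_1,y_2$ at the ends of one diagonal, and $y_3$ and $-id$, with $y_3,d$ real, at the ends of the other. Then
\[
 \dot y_1=-2d\,y_2y_3,\qquad \dot y_2=-2d\,y_1y_3,\qquad \dot y_3=2d\,y_1y_2,\qquad \dot d=2y_1y_2y_3 .
\]
The phases stay frozen. Moreover $y_3$ grows even if it is initially zero, so it needs no seed. If the vertex carrying $d$ is close to the origin, the rectangle merges two perpendicular frequencies into their sum, approximately. Repeating this step gives a cascade.

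The term $2Ma_p$ is harmless, because it rotates all the phases together. The self-interaction is not. It rotates each phase at its own speed and destroys the real subspace.

To remove it, we replace each frequency by a translate of a finite set $\Gamma$, and each amplitude $x$ by $x\phi$, where $\phi$ is a unimodular function on $\Gamma$. If $Q(\phi)=\mu\phi$, the rectangles inside a copy of $\Gamma$ add $2\mu|x|^2x$ to the equation. So we need $\mu=1/2$. The obvious choices of $\phi$ give integer values of $\mu$, but a suitable $5\times5$ matrix gives $\mu=-11/4$, and the values add under products.

What remains is to find sets of frequencies with exactly the rectangles we want. We build them in a space of higher dimension and project them to the plane.

\section{Configurations, products, projections}
\label{sec:conf}

\subsection{Corners and closed configurations}

\begin{definition}
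A \emph{configuration} is a countable set $\Lambda\subset\C^D$. A \emph{corner} of $\Lambda$ is a triple $(A,B,C)$ of distinct points of $\Lambda$ such that
\[
 A-B=i\kappa(C-B)\qquad\mbox{for some }\kappa\in\R .
\]
We call $|\kappa|$ its \emph{ratio}. The points $A,B,C$ and $A-B+C$ form a \emph{rectangle}, in which $B$ is opposite to $A-B+C$. We say that $\Lambda$ is \emph{closed} if it contains the fourth vertex of each of its corners. In that case, for $x\in\ell^1(\Lambda)$, we set
\[
 Q_\Lambda(x)_P=\sum x_A\bar x_Bx_C ,
\]
with one term for each rectangle of $\Lambda$ with vertex $P$, where $B$ is opposite to $P$.
\end{definition}

The set of ratios of $\Lambda$ is invariant under inversion. For $D=1$ the corners are the usual right angles. If $\Lambda\subset\Z[i]$ is closed and $a$ is supported in $\Lambda$, then $Q(a)$ is supported in $\Lambda$ and equals $Q_\Lambda(a)$.

\subsection{Products and grids}

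\begin{lemma}
\label{lem:product}
Assume that the sets of ratios of $\Lambda_1,\dots,\Lambda_m$ are pairwise disjoint. Then every corner of $\Lambda_1\times\dots\times\Lambda_m$ is a corner in one factor and is constant in the others. In particular, the product is closed if the factors are.
\end{lemma}
\textbf{Proof:}
In each factor we have $A_j-B_j=i\kappa(C_j-B_j)$, with the same $\kappa\neq0$. So $A_j,B_j,C_j$ either coincide or form a corner of ratio $|\kappa|$. The second case occurs for exactly one $j$.
\qed

For $j\geq1$ and $2\leq k,l\leq5$ consider the \emph{grid}
\[
 \mathcal G_j(k,l)=\{p+i\,20^jq:\ p=0,\dots,k-1,\ q=0,\dots,l-1\}\subset\Z[i].
\]
Two differences $p+i20^jq$ and $p'+i20^jq'$ of its points are perpendicular only if $pp'=qq'=0$, because $|pp'|\leq16<20^{2j}$. Hence the grid is closed and its rectangles are those with sides parallel to the axes. Its ratios larger than $1$ lie in $[20^j/4,\,4\cdot20^j]$, and $1$ is not a ratio. So grids with different $j$ have disjoint sets of ratios.

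\subsection{Projection to the lattice}

\begin{definition}
A configuration $\Lambda\subset\C^D$ is \emph{admissible} if there is a finite set $\mathcal F\subset\mathbb Q(i)^D$ such that every point of $\Lambda$ has the form $2^kP+P'$, with $k\geq0$ an integer and $P,P'\in\mathcal F$.
\end{definition}

Let $q$ be a common denominator for $\mathcal F$. For $\omega\in\Z[i]^D$ we put $\pi(P)=q\sum_jP_j\omega_j$. Then $\pi(\Lambda)\subset\Z[i]$.

\begin{lemma}
\label{lem:proj}
Let $\Lambda$ be admissible. For every large integer $R$ there exists $\omega$, with all $\re\omega_j$ and $\mathrm{Im}\,\omega_j$ in $[R,2R]$, such that $\pi$ is injective on $\Lambda$ and the corners of $\pi(\Lambda)$ are exactly the images of the corners of $\Lambda$.
\end{lemma}
\textbf{Proof:}
For $A,B,C\in\Lambda$ with $A\neq B$ and $C\neq B$ consider the quadratic form
\[
 F(\omega)=\re\big(\pi(A-B)\,\overline{\pi(C-B)}\big)
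\]
in $2D$ real variables. If $A-B$ and $C-B$ are independent over $\C$, then $F\not\equiv0$. If $A-B=\zeta(C-B)$, then $F=\re\zeta\,|\pi(C-B)|^2$. So $F\equiv0$ exactly for the corners. It is enough to find $\omega$ at which none of the nonzero forms $F$ vanishes. The forms with $A=C$ then give injectivity.

Each $F$ is a sum of $16$ terms $2^kf$, where $f$ belongs to a fixed finite family of forms with integer coefficients. On our box of integer points $16|f|\leq K$, where $K=O(R^2)$. Order the terms by their exponents $k$. Split them into groups wherever two consecutive exponents differ by more than $\log_2K$.

Assume that $F(\omega)=0$, and let $k'$ be the smallest exponent outside the first group. The value of the first group at $\omega$ has modulus less than $2^{k'}$, while the value of the rest is a multiple of $2^{k'}$. So both vanish. By induction every group vanishes at $\omega$.

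If $F\not\equiv0$, some group is a nonzero form. The exponents in a group differ by at most $15\log_2K$. Hence, up to a power of $2$, this form belongs to a list of $O((\log R)^{16})$ nonzero forms, the same for all $A,B,C$. Each of them has $O(R^{2D-1})$ zeros in the box, which contains more than $R^{2D}$ points.
\qed

\section{The cancellation mechanism---the main theorem}
\label{sec:main}

\subsection{The cluster $\Gamma$}

Let
\[
 \Gamma=\mathcal G_1(5,5)\times\mathcal G_2(5,5)\times\mathcal G_3(3,4)\subset\C^3 .
\]
This is a closed configuration of $7500$ points. Its ratios larger than $1$ lie in $[5,32000]$, and $1$ is not a ratio.

\begin{lemma}
\label{lem:phi}
There exists $\phi:\Gamma\to\C$ with $|\phi|=1$ and $Q_\Gamma(\phi)=\frac12\phi$.
\end{lemma}
\textbf{Proof:}
Let $\beta=(-1+i\sqrt{15})/4$. Then $|\beta|=1$, $\re\beta=-1/4$ and $\re\beta^2=-7/8$. Consider the sequence
\[
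 (b_0,\dots,b_4)=(1,\beta,\bar\beta,\bar\beta,\beta),
\]
indexed by $\Z_5$. We have $\sum_kb_k=0$ and, for $l\neq0$,
\[
 \sum_kb_k\bar b_{k+l}=1+2\re\beta+2\re\beta^2=-\frac54 .
\]
So the matrix $\psi_{pq}=b_{p-q}$ satisfies $J\psi=0$ and $\psi\psi^*=\frac{25}4I-\frac54J$, where $J$ is the matrix of ones. Therefore $\psi\psi^*\psi=\frac{25}4\psi$. Regarding $\psi$ as a function on a $5\times5$ grid we obtain
\[
 Q(\psi)_{pq}=\sum_{p'\neq p,\ q'\neq q}\psi_{pq'}\bar\psi_{p'q'}\psi_{p'q}=\Big(\frac{25}4-5-5+1\Big)\psi_{pq}=-\frac{11}4\psi_{pq}.
\]
On the $3\times4$ grid the constant function $1$ satisfies $Q(1)=2\cdot3=6$. Take $\phi=\psi\otimes\psi\otimes1$. All three factors are unimodular, so Lemma~\ref{lem:product} gives $Q_\Gamma(\phi)=(-\frac{11}4-\frac{11}4+6)\phi=\frac12\phi$.
\qed

\subsection{The cancellation theorem}

\begin{theorem}
\label{thm:cancel}
Let $\Lambda$ be a closed admissible configuration with no ratio in $[5,32000]$. Let $\pi:\Lambda\times\Gamma\to\Z^2$ be given by Lemma~\ref{lem:proj}. Assume that $x(t)$ is a $C^1$ curve in $\ell^1(\Lambda)$ which solves
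\begin{equation}
 i\dot x=2Q_\Lambda(x). \label{eq:reduced}
\end{equation}
Put $M=7500\sum_P|x_P(0)|^2$. Then
\[
 a_{\pi(P,\gamma)}(t)=e^{-2iMt}\phi_\gamma\,x_P(t),\qquad a_p(t)=0\ \mbox{ for }p\notin\pi(\Lambda\times\Gamma),
\]
is a solution of (\ref{eq:rs}).
\end{theorem}
\textbf{Proof:}
The product $\Lambda\times\Gamma$ is admissible, and it is closed by Lemma~\ref{lem:product}. Its image under $\pi$ is closed and has the same rectangles. The sum $\sum_P\bar x_PQ_\Lambda(x)_P$ is real, so (\ref{eq:reduced}) preserves $\sum|x_P|^2$ and $M(a(t))=M$.

Every rectangle of the product lies in one of the two factors. Using $|\phi|=1$ and Lemma~\ref{lem:phi} we get
\[
 Q(a)_{\pi(P,\gamma)}=e^{-2iMt}\phi_\gamma\Big(Q_\Lambda(x)_P+\frac12|x_P|^2x_P\Big).
\]
When this is inserted into (\ref{eq:rs2}), the last term cancels the self-interaction. What remains is (\ref{eq:reduced}).
\qed

\section{Prescribed dynamics on finitely many modes}
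\label{sec:univ}

In this section we prove Theorem~\ref{thm:univ} and Corollary~\ref{col:dense}.

\subsection{Reduction to rotations}

For $z\in S^n$ let
\[
 Z(z)=(1,\,1+z_0,\,1-z_0,\,\dots,\,1+z_n,\,1-z_n).
\]
The norm of $Z$ is constant on the sphere. Along an orbit of $X$ we have $\dot Z=W(z)$, with $W$ polynomial and perpendicular to $Z$. Hence $\dot Z=\Omega(z)Z$, where $\Omega=(WZ^T-ZW^T)/|Z|^2$ is an antisymmetric matrix of polynomials of degree at most $\delta=\deg X+1$.

Let $Y=Z^{\otimes\delta}$. Then $\dot Y$ is the sum of the $\delta$ terms obtained by applying $\Omega(z)$ to one factor. Every polynomial of degree at most $\delta$ in $z$ is a linear function of $Y$. Therefore $\dot Y=\sum_kY_kA_kY$ with constant real antisymmetric matrices $A_k$. The functions $1+z_j$ are among the entries of $Y$.

In other words, the equation for $Y$ is a sum of \emph{gates}. A gate $(i,j,k)$, $i<j$, with coefficient $c\in\R$ contributes
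\begin{equation}
 cY_kY_j\ \mbox{ to }\dot Y_i,\qquad -cY_kY_i\ \mbox{ to }\dot Y_j . \label{eq:gate}
\end{equation}
We list all such triples as $(i_e,j_e,k_e)$, $e=1,\dots,E$, allowing zero coefficients. The list depends only on $n$ and $\delta$.

We need gates which overlap as little as possible. Take $N>6\cdot4^E$ and introduce variables $y_\nu$, $\nu=(i,m)$, with $m\in\Z_N$. For each $e$ and $m$ we install a gate, with the coefficient of $e$, on the variables
\[
 \nu_1=(i_e,m),\qquad \nu_2=(j_e,m+4^e),\qquad \nu_3=(k_e,m+3\cdot4^e).
\]
Then $y_{(i,m)}(t)=Y_i(t)$ solves the new system. The numbers $\pm4^e,\pm2\cdot4^e,\pm3\cdot4^e$ are nonzero and distinct in $\Z_N$. So every new gate has three distinct variables, and \emph{two gates share at most one variable}.

\subsection{The configuration}

Let $G$ be the vector space over $\F_2$ with a basis $\{e_\nu\}$ indexed by the variables. For a gate $f$ with variables $\nu_1,\nu_2,\nu_3$ we write
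\[
 t_1=e_{\nu_1},\quad t_2=e_{\nu_2},\quad t_3=e_{\nu_3},\quad t_4=t_1+t_2+t_3,\qquad T_f=\{t_1,t_2,t_3,t_4\}.
\]
The set $T_f$ is a coset of the plane $V_f=\{0,t_1+t_2,t_1+t_3,t_2+t_3\}$. Let $T$ consist of all the $e_\nu$ and of the elements $t_4$ of all the gates.

\begin{lemma}
\label{lem:coset}
If $t,t'\in T$ are distinct and $t+t'\in V_f$, then $t,t'\in T_f$.
\end{lemma}
\textbf{Proof:}
The element $t+t'$ is the sum of two basis vectors whose variables belong to $f$. If $t$ and $t'$ are basis vectors, we are done. If $t$ is the element $t_4$ of a gate $f'$ and $t'$ is a basis vector, then $f'$ contains these two variables, so $f'=f$ and $t,t'\in T_f$. Finally, the sum of the elements $t_4$ of two different gates involves at least four basis vectors.
\qed

To each gate $f$ we assign two grids $\mathcal G_f^+$ and $\mathcal G_f^-$ of the form $\mathcal G_j(2,2)$, all with different $j\geq4$. We identify each of them with $\F_2^2$, so that opposite vertices differ by $(1,1)$. Choose linear isomorphisms $\tau_f^\pm:\F_2^2\to V_f$ with
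\[
 \tau_f^+(1,1)=t_2+t_3,\qquad \tau_f^-(1,1)=t_1+t_3 .
\]
We also identify $T$ with a set of integers on the real axis, which has no corners. A point $P=(t,(r_f^+,r_f^-)_f)$ of the product $T\times\prod_f(\mathcal G_f^+\times\mathcal G_f^-)$ has a \emph{type} and a \emph{sign},
\[
 \tau(P)=t+\sum_f\big(\tau_f^+(r_f^+)+\tau_f^-(r_f^-)\big)\in G,\qquad \epsilon(P)=\prod_f(-1)^{r_{f,1}^-r_{f,2}^-}.
\]
Let $\Lambda$ be the set of points whose type belongs to $T$. Every element of $T$ is the type of some point.

By Lemma~\ref{lem:product}, a corner of $\Lambda$ moves in a single grid $\mathcal G_f^\pm$. By Lemma~\ref{lem:coset} its types lie in $T_f$, and then so does the type of the fourth vertex. Thus $\Lambda$ is closed. A point of type $t$ lies in exactly two rectangles for each gate $f$ with $t\in T_f$, and in no others. These two rectangles are as follows.
\begin{itemize}
\item In the direction of $\mathcal G_f^+$ the diagonals have types $\{t_1,t_4\}$ and $\{t_2,t_3\}$, and the product of the four signs is $+1$.
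\item In the direction of $\mathcal G_f^-$ the diagonals have types $\{t_1,t_3\}$ and $\{t_2,t_4\}$, and the product of the four signs is $-1$.
\end{itemize}

\subsection{The conclusion}

\textbf{Proof of Theorem~\ref{thm:univ}:}
We look for a solution of (\ref{eq:reduced}) of the form $x_P=\epsilon(P)\xi_{\tau(P)}$. Write $\xi_l$ for $\xi_{t_l}$. The gate $f$ contributes to $i\dot\xi_1,\dots,i\dot\xi_4$, in this order,
\[
 2\xi_2(\xi_3\bar\xi_4-\xi_4\bar\xi_3),\quad 2\xi_1(\xi_4\bar\xi_3-\xi_3\bar\xi_4),\quad 2\xi_4(\xi_1\bar\xi_2-\xi_2\bar\xi_1),\quad 2\xi_3(\xi_2\bar\xi_1-\xi_1\bar\xi_2).
\]
Take $\xi_{e_\nu}=y_\nu(t)$, which is real, and $\xi_4=-ic/4$, where $c$ is the coefficient of $f$. Then the last two contributions vanish, and the first two give exactly (\ref{eq:gate}). So $x$ solves (\ref{eq:reduced}).

The configuration $\Lambda$ is finite and has no ratio in $[5,32000]$, so Theorem~\ref{thm:cancel} applies. We take $\Sigma=\pi(\Lambda\times\Gamma)$, and for $p_j$ a mode whose type carries $1+z_j$. These coordinates also show that the resulting polynomial map $\Psi$ is an embedding.
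\qed

\noindent\textbf{Proof of Corollary~\ref{col:dense}:}
We argue as in \cite{TdL}. Start from a smooth vector field on $\mathcal M$ and embed $\mathcal M$ in some $S^n$. Extend the field to $S^n$ with a normal contraction so strong that $\mathcal M$ is $(r+1)$-normally hyperbolic. Approximate the extension in $C^{r+1}$ by a polynomial map $P$, and let $X=P-\langle P,z\rangle z$. By the persistence theorem for normally hyperbolic manifolds \cite{HPS}, $X$ has an invariant manifold $C^{r+1}$-close to $\mathcal M$. The field induced on it is $C^r$-close to the given one. Now apply Theorem~\ref{thm:univ} to $X$.
\qed

\section{Diffusion from finitely many modes}
\label{sec:diffusion}

In this section we prove Theorem~\ref{thm:cascade}. The cascade follows the frequencies $(1+i)^ni^j$, $j\in\Z_4$, in which two neighbours of generation $n$ add up to a point of generation $n+1$. This set has too many right angles. We remove the unwanted ones by adding bounded coordinates.

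\subsection{The configuration}

We work in $\C^{10}$ with a basis $v,w,u_1^r,u_2^r$, $r\in\Z_4$, and we put $u_3^r=-u_1^r-u_2^r$. Dropping the index $r$, we note two facts.
\begin{itemize}
\item The sum $u_\sigma+u_{\sigma'}$ equals $2u_\sigma$ if $\sigma=\sigma'$, and minus the third vector otherwise.
\item No two of the six vectors $u_1,u_2,u_3,u_1-u_2,u_2-u_3,u_3-u_1$ are proportional.
\end{itemize}
We say that $r\in\Z_4$ is \emph{active at step $n$} if $r\equiv n$ or $r\equiv n-1$. Let $\rho_0^r=1$ and
\[
 \rho_{n+1}^r=-\tfrac12\rho_n^r\ \mbox{ if $r$ is active at step $n$},\qquad \rho_{n+1}^r=\rho_n^r\ \mbox{ otherwise}.
\]
Put $m_{n,j}=(1+i)^ni^j$. Since $(1+i)^4=-4$, we have
\begin{equation}
 m_{n+4,j}\,\rho_{n+4}^r=-m_{n,j}\,\rho_n^r . \label{eq:period}
\end{equation}

Fix a positive integer $L$. For $n\geq0$, \emph{generation $n$} consists of the $324$ points
\[
 X(n,j,\sigma)=m_{n,j}\Big(Lv+\sum_r\rho_n^ru_{\sigma_r}^r\Big)+(-1)^ji^nw,\qquad j\in\Z_4,\quad \sigma\in\{1,2,3\}^{\Z_4}.
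\]
Let $\alpha=(1+i)/2$. The points $X=X(n,j,\sigma)$ and $X'=X(n,j+1,\sigma')$ are opposite vertices of a square, whose other two vertices are
\begin{eqnarray}
 \alpha X+\bar\alpha X'&=&m_{n+1,j}\Big(Lv+\sum_r\rho_n^r\,\frac{u_{\sigma_r}^r+u_{\sigma'_r}^r}2\Big)+(-1)^ji^{n+1}w, \label{eq:child}\\
 \bar\alpha X+\alpha X'&=&\bar\alpha\,m_{n,j}\sum_r\rho_n^r\big(u_{\sigma_r}^r-u_{\sigma'_r}^r\big)-(-1)^ji^{n+1}w . \label{eq:pivot}
\end{eqnarray}
We call $(X,X')$ a \emph{couple} of step $n$ if $\sigma_r\neq\sigma'_r$ exactly for the two active values of $r$. In this case we call (\ref{eq:child}) its \emph{child} and (\ref{eq:pivot}) its \emph{pivot}. The child is $X(n+1,j,\sigma'')$, where $\sigma''_r$ is the third index for active $r$, and $\sigma''_r=\sigma_r$ otherwise.

By (\ref{eq:period}) the set of pivots of step $n$ depends only on $n\in\Z_4$, which we call their \emph{class}. The \emph{support} of a pivot is the set of $r$ for which it has a nonzero component in the span of $u_1^r,u_2^r$. For class $n$ the support is $\{n-1,n\}$, so different classes are disjoint.

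There are $4\cdot81\cdot4=1296$ couples at each step. Each point of generation $n$ belongs to $8$ of them, and each point of generation $n+1$ is the child of $4$. A pivot does not depend on the two inactive indices. It is also unchanged if we replace $j$ by $j+2$ and exchange $\sigma$ and $\sigma'$, and there are no other coincidences within a step. So each class has $72$ pivots, and each of them serves $18$ couples at every step of that class.

Let $\Lambda$ consist of all the generations and all the pivots. By (\ref{eq:period}) it is admissible.

\subsection{The rectangles of the configuration}

\begin{lemma}
\label{lem:closed}
Every corner of $\Lambda$ lies in the square formed by a couple, its child and its pivot. In particular, $\Lambda$ is closed and its only ratio is $1$.
\end{lemma}
\textbf{Proof:}
Let $o(P)\in\{\pm1,\pm i\}$ be the $w$-coordinate of $P\in\Lambda$. It is real for the even generations and for the pivots of odd class, and imaginary for the other points. Define, up to sign,
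\[
 \widehat P=\big(P-o(P)w\big)/\sqrt{o(P)} .
\]
Since $m_{n,j}^2=2^n(-1)^ji^n$, for a point of generation $n$ and for a pivot of step $n$ we have, respectively,
\begin{equation}
 \widehat P=\pm2^{n/2}\Big(Lv+\sum_r\rho_n^ru_{\sigma_r}^r\Big),\qquad
 \widehat P=\pm2^{(n-1)/2}\sum_r\rho_n^r\big(u_{\sigma_r}^r-u_{\sigma'_r}^r\big). \label{eq:hat}
\end{equation}
In both cases $\widehat P$ has real coordinates.

Let $(A,B,C)$ be a corner. If two of the numbers $o(A),o(B),o(C)$ coincide, then all three do. Then $A-B$ and $C-B$ are real vectors multiplied by the same complex number, which is impossible for a corner.

So these three numbers form a right angle inscribed in the unit circle. Hence $o(C)=-o(A)$, $o(B)=\pm i\,o(A)$, and the ratio is $1$. Exchanging $A$ and $C$ if necessary, we have $B=\alpha A+\bar\alpha C$. As $i\bar\alpha=\alpha$, this gives
\begin{equation}
 \sqrt2\,\widehat B=\pm\widehat A\pm\widehat C . \label{eq:rel}
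\end{equation}
We distinguish four cases.

\begin{itemize}
\item \emph{$A$ and $C$ are pivots.}

Then $B$ is a pivot. The classes of $A$ and $C$ have the same parity, and the class of $B$ has the other parity. If $A$ and $C$ have the same class, the support of $B$ is contained in their common support. If not, the support of $B$ is all of $\Z_4$. Both are impossible.

\item \emph{One of $A,C$ is a pivot $P$, and the other is $X=X(n,j,\sigma)$.}

The $v$-coordinate of $X$ is $1\pm i$ times that of $B$. So $B=X(n-1,j',\tilde\sigma)$ with $j'\in\{j,j+1\}$. The $v$-coordinates fix the signs in (\ref{eq:rel}), and we obtain
\[
 \pm\widehat P=2^{n/2}\sum_r\big(\rho_{n-1}^ru_{\tilde\sigma_r}^r-\rho_n^ru_{\sigma_r}^r\big).
\]
If $r$ is active at step $n-1$, the corresponding term is a nonzero multiple of $u_{\tilde\sigma_r}^r+\frac12u_{\sigma_r}^r\neq0$. So these two values of $r$ form the support of $P$. For them $\tilde\sigma_r\neq\sigma_r$, since the term must be proportional to a difference. For the other two values the term vanishes, so $\tilde\sigma_r=\sigma_r$.

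Therefore $X$ is the child of a couple containing $B$. The pivot of this couple and the point $P$ both satisfy one of the equations $B=\alpha X+\bar\alpha P$, $B=\bar\alpha X+\alpha P$. The $v$-coordinates decide which one, so the two points coincide.

\item \emph{$A$ and $C$ belong to the same generation $n$.}

Since $o(C)=-o(A)$, they are $X(n,j,\sigma)$ and $X(n,j+1,\sigma')$ in some order, and $B$ is (\ref{eq:child}) or (\ref{eq:pivot}). We have to show that they form a couple.

If $B$ is (\ref{eq:child}), it belongs to generation $n+1$. Then $u_{\sigma_r}^r+u_{\sigma'_r}^r$ must be of the form $-u_l^r$ for active $r$, and of the form $2u_l^r$ for the others. This is the definition of a couple.

If $B$ is (\ref{eq:pivot}), it is a pivot of class $n$ or $n+2$, with support $\{r:\sigma_r\neq\sigma'_r\}$. Class $n$ gives a couple. To exclude class $n+2$, take $r\equiv n+2$, which is not active at steps $n$ and $n+1$. By (\ref{eq:hat}), the $r$-component of a pivot of step $n+2$ is a difference $u^r_l-u^r_{l'}$ multiplied by a number of modulus $2^{(n+1)/2}|\rho_n^r|$. For (\ref{eq:pivot}) this modulus is twice smaller.

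\item \emph{$A$ and $C$ belong to generations $n>n'$, in some order.}

Here $n-n'$ is even, and $B$ belongs to some generation $k$. The $v$-coordinate of (\ref{eq:rel}) reads $2^{n/2}\pm2^{n'/2}=2^{(k+1)/2}$. This forces the minus sign, $n=n'+2$ and $k=n'-1$. Take $r\equiv n'$, so that $\rho_n^r=\rho_{n'}^r/4$ and $\rho_k^r=\rho_{n'}^r$. The $r$-component of (\ref{eq:rel}) becomes
\[
 \tfrac12u_{l}^r=u_{l'}^r+u_{l''}^r
\]
for some indices $l,l',l''$, which is impossible.
\end{itemize}
\qed

\subsection{The reduced equations}

We put the real amplitude $y_n$ at all the points of generation $n$, and the amplitude $-ig_r/8$, with $g_r$ real, at all the pivots of class $r$. By Lemma~\ref{lem:closed} and the numbers $4$, $8$ and $18$ found above, (\ref{eq:reduced}) becomes
\begin{equation}
 \dot y_n=g_{n-1}y_{n-1}^2-2g_ny_ny_{n+1},\qquad \dot g_r=288\sum_{n\equiv r}y_n^2y_{n+1}. \label{eq:dyadic}
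\end{equation}
Here $y_{-1}=0$, and the index of $g$ is taken in $\Z_4$. We use the initial condition
\[
 y_0=1,\qquad y_n=0\ \ (n\geq1),\qquad g_r=1\ \ (r\in\Z_4).
\]

\begin{lemma}
\label{lem:global}
The solution exists for all $t\geq0$ and satisfies
\[
 y_n\geq0,\qquad 1\leq g_r\leq17,\qquad \sum_n2^ny_n^2=1 .
\]
\end{lemma}
\textbf{Proof:}
The vector field is a continuous polynomial on the Hilbert space with squared norm $\sum2^ny_n^2+\sum g_r^2$. Direct differentiation shows that $\sum2^ny_n^2$ and $\sum g_r^2+288\sum y_n^2$ are constant, so the solution is global.

As long as all the $g_r$ are positive, $y_n$ solves a linear equation with a nonnegative source. Hence $y_n\geq0$ and the $g_r$ do not decrease. So this holds for all $t\geq0$. Finally $\sum g_r^2\leq292$ and $g_r\geq1$ give $g_r^2\leq289$.
\qed

The Hilbert space above embeds in $\ell^1$. So we have obtained a solution of (\ref{eq:reduced}) which is $C^1$ and bounded in $\ell^1(\Lambda)$.

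\subsection{Estimates for the position of the energy}

Let $\theta=\sqrt2$. The first estimate shows that the energy leaves the low generations.

\begin{lemma}
\label{lem:lower}
We have $\sum_n\theta^ny_n^2\leq C/(1+t)$.
\end{lemma}
\textbf{Proof:}
We introduce
\[
 \mathcal N=\sum\theta^ny_n^2,\qquad \mathcal K=\sum\theta^ny_ny_{n+1},\qquad \mathcal P=\sum\theta^ny_n^2y_{n+1},\qquad \mathcal C=\sum\theta^ny_n^3 .
\]
From (\ref{eq:dyadic}) and Lemma~\ref{lem:global},
\begin{eqnarray*}
 \dot{\mathcal N}&=&-(4-2\theta)\sum\theta^ng_ny_n^2y_{n+1}\ \leq\ -\mathcal P,\\
 \dot{\mathcal K}&\geq&\mathcal C-34\sum\theta^n\big(y_ny_{n+1}^2+y_ny_{n+1}y_{n+2}\big).
\end{eqnarray*}
Each of the two sums in the last line is at most $\sqrt{\mathcal P\mathcal C}$. To see this, factor out $y_ny_{n+1}^{1/2}$ and use the Cauchy--Schwarz inequality, together with $\sum\theta^ny_{n+1}^3\leq\mathcal C$ and $\sum\theta^ny_{n+1}y_{n+2}^2\leq\mathcal C$. Hence $\dot{\mathcal K}\geq\frac12\mathcal C-2312\,\mathcal P$. Since $0\leq\mathcal K\leq\mathcal N$, the function $\mathcal L=\mathcal N-\mathcal K/2312$ satisfies
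\[
 \mathcal L\asymp\mathcal N,\qquad \dot{\mathcal L}\leq-c\,\mathcal C .
\]

It remains to bound $\mathcal C$ from below. Note that $0<\mathcal N\leq1$. Let $k$ be the first integer with $\theta^{-k}\leq\mathcal N/2$. The terms with $n\geq k$ contribute at most $\theta^{-k}\sum2^ny_n^2\leq\mathcal N/2$ to $\mathcal N$. Applying H\"older's inequality to the others,
\[
 \mathcal N/2\leq C\,\mathcal C^{2/3}\theta^{k/3}\leq C\,\mathcal C^{2/3}\mathcal N^{-1/3}.
\]
So $\mathcal C\geq c\,\mathcal N^2$ and $\dot{\mathcal L}\leq-c\,\mathcal L^2$, which gives the assertion.
\qed

The second estimate limits the speed of the cascade.

\begin{lemma}
\label{lem:upper}
For $s\geq1$ we have $\sum_n2^{ns}y_n^2\leq C_s(1+t)^{2(s-1)}$.
\end{lemma}
\textbf{Proof:}
Let $E_n=\sum_{k\geq n}2^ky_k^2$, so that $E_0=1$. For $n\geq1$ we have $E_n(0)=0$ and
\[
 0\leq\dot E_n=2^{n+1}g_{n-1}y_{n-1}^2y_n\leq68\,\theta^{-n}E_{n-1}\sqrt{E_n}.
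\]
Since $E_{n-1}$ does not decrease, $\sqrt{E_n(t)}\leq34\,t\,\theta^{-n}E_{n-1}(t)$.

Let $n_0$ be the first integer with $\theta^{n_0}\geq68(1+t)$. For $n\geq n_0$ we get $E_n\leq E_{n-1}^2/4$, and so $E_{n_0+k}\leq4^{-2^k}$. Therefore
\[
 \sum_n2^{ns}y_n^2\leq2^{n_0(s-1)}\Big(1+\sum_{k\geq0}2^{k(s-1)}4^{-2^k}\Big)\leq C_s(1+t)^{2(s-1)} .
\]
\qed

\subsection{The conclusion}

\textbf{Proof of Theorem~\ref{thm:cascade}:}
By Lemma~\ref{lem:closed} we can apply Theorem~\ref{thm:cancel} to $\Lambda$ and to the solution of (\ref{eq:dyadic}). We obtain a solution $a(t)$ of (\ref{eq:rs}), bounded in $\ell^1$. At time zero only generation $0$ and the pivots are excited, which makes $7500\cdot(324+288)$ modes.

Let $q$ and $R$ be as in Lemma~\ref{lem:proj}. All the coordinates of the points of $\Lambda\times\Gamma$, except the $v$-coordinate, are bounded independently of $L$. So for large $L$ the modes over the pivots satisfy $|p|\leq CqR$, and the modes over generation $n$ satisfy $|p|\asymp\theta^nLqR$. The constants do not depend on $L$. In particular $H(a(0))\asymp(LqR)^2$, and the upper bound in (\ref{eq:rate}) follows from Lemma~\ref{lem:upper}.

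Now let $\delta>0$ and consider the modes with $|p|<\delta LqR(1+t)$. Those over the pivots carry a kinetic energy at most $C(qR)^2$. The others belong to generations with $\the\theta^n\leq C\delta(1+t)$, so by Lemma~\ref{lem:lower} they carry at most
\[
 C(LqR)^2\,\delta(1+t)\sum_n\theta^ny_n^2\leq C\delta(LqR)^2 .
\]
Together this is at most a fraction $C(L^{-2}+\delta)$ of the conserved quantity $H$. We may assume $\varepsilon<1$. Taking $L$ large and $\delta$ small gives (\ref{eq:escape}), which implies the lower bound in (\ref{eq:rate}).
\qed

\section{Back to the Schr\"odinger equation}
\label{sec:nls}

\subsection{The torus}

\textbf{Proof of Theorem~\ref{thm:torus}:}
The approximation argument is standard, see \cite{CK,CF}. Write $\widehat u_\lambda(t,p)=\lambda e^{-i|p|^2t}b_p(\tau)$ with $\tau=\lambda^2t$. Then
\[
 i\partial_\tau b_p=\sum_{p_1-p_2+p_3=p}e^{-i\Omega\tau/\lambda^2}b_{p_1}\bar b_{p_2}b_{p_3},\qquad \Omega=|p_1|^2-|p_2|^2+|p_3|^2-|p|^2 .
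\]
The function $a$ satisfies this equation up to the terms with $\Omega\neq0$. Both $a$ and $\dot a$ are bounded in $\ell^1$, and $\Omega$ is an integer. So an integration by parts bounds the integral of these terms over $[0,\tau]$ by $C\lambda^2(1+\tau)$ in $\ell^1$. As long as $\|b-a\|_{\ell^1}\leq1$, Gronwall's inequality gives
\[
 \|b(\tau)-a(\tau)\|_{\ell^1}\leq C\lambda^2(1+\tau)e^{C\tau}.
\]
For $\tau\leq c_0\log(1/\lambda)$, with $c_0$ and $\lambda$ small, this is less than $\lambda$. This proves (\ref{eq:approx}).

Let now $a$ be given by Theorem~\ref{thm:cascade} and let $\tau=c_0\log(1/\lambda)$. By (\ref{eq:escape}), and by (\ref{eq:rate}) with $s=2$, an annulus $c\tau\leq|p|\leq C\tau$ contains a fraction $1-2\varepsilon$ of the kinetic energy of $a(\tau)$. On this annulus the $h^1$ norm of $b-a$ is $O(\lambda\tau)$, which tends to zero with $\lambda$. The remaining assertions follow.
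\qed

\subsection{The waveguide}

We use the modified wave operators of \cite[Theorem~1.2]{HPTV}, in the following form. Fix $N\geq30$. Let $G_0$ be a Schwartz function on $\R\times\T^2$, small enough in the weighted Sobolev norm $S^+$ of that paper. Let $G(\tau)$ be such that $G(0)=G_0$ and $\widehat G(\tau,\xi,\cdot)$ solves (\ref{eq:rs}) for each $\xi\in\R$. Then (\ref{eq:nls}) has a solution $U\in C((0,\infty);H^N)$ with
\begin{equation}
 \|U(t)-e^{it\Delta}G(\pi\log t)\|_{H^N}\to0\qquad\mbox{as }t\to\infty . \label{eq:wave}
\end{equation}
The Fourier transform is normalized as in \cite{HPTV}.

\medskip
\noindent\textbf{Proof of Theorem~\ref{thm:guide}:}
Fix a smooth compactly supported function $\chi$, with $0\leq\chi\leq1$ and $\chi=1$ on $[-1,1]$. Let $a$ be given by Theorem~\ref{thm:cascade} or by Theorem~\ref{thm:univ}, and put
\[
 \widehat G(\tau,\xi,p)=\eta\chi(\xi)\,a_p\big(\eta^2\chi(\xi)^2\tau\big).
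\]
This solves (\ref{eq:rs}) for each $\xi$. The function $G(0)$ is Schwartz, and it is small when $\eta$ is small. So (\ref{eq:wave}) holds for some solution $U$.

In the first case (\ref{eq:rate}) gives $\|G(\tau)\|_{H^s}\asymp(1+\tau)^{s-1}$, where the lower bound comes from $|\xi|\leq1$. In the second case $|\widehat G(\tau,\xi,p_j)|=\eta(1+z_j(\eta^2\tau))$ for $|\xi|\leq1$. Since $e^{it\Delta}$ preserves the moduli of the Fourier transform, both assertions follow from (\ref{eq:wave}).
\qed

\end{document}
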